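\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\C{{\mathbb C}}
\newcommand\N{{\mathbb N}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\cN{{\mathcal N}}
\newcommand\cX{{\mathcal X}}
\newcommand\cE{{\mathcal E}}
\newcommand\cA{{\mathcal A}}
\newcommand\cS{{\mathcal S}}
\newcommand\dist{\operatorname{dist}}
\newcommand\diam{\operatorname{diam}}
\newcommand\inte{\operatorname{int}}
\newcommand\sub{\subseteq}
\newcommand\eps{\epsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Quasisymmetric embeddings of square Sierpi\'nski carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the only quasisymmetric embeddings of a standard square Sierpi\'nski carpet $S_p$ into itself are the similarities onto its cells. No assumption is made on the image. More generally, a quasisymmetric embedding of a connected open part of a symmetric grid carpet into another such carpet is a similarity, provided that the conformal dimension of the target does not exceed that of the source. For grid carpets without symmetry, we prove that quasisymmetries between connected open subsets are affine.
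\end{abstract}

\maketitle

\section{Introduction}

Let $p\ge3$ be an integer, and cut $Q=[0,1]^2\sub\R^2\cong\C$ into $p^2$ equal closed squares. Keep some of them, in such a way that the complement of their union in $Q$ consists of one or more Jordan regions whose closures are pairwise disjoint and lie in $\inte(Q)$. Repeat this pattern, without rotating it, in each square that was kept, and continue in this way. We call the limit set $K$ a \emph{grid carpet} with \emph{base} $p$. The scaled copies of $K$ in the squares that are kept at the various stages are its \emph{cells}. A grid carpet is \emph{symmetric} if it is invariant under the eight symmetries of $Q$. If $p$ is odd and only the central square is discarded, one obtains the \emph{standard carpet} $S_p$.

An embedding $f$ of a subset of $\C$ into $\C$ is \emph{quasisymmetric}, or more precisely $\eta$-\emph{quasisymmetric}, if
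$$
\frac{|f(x)-f(y)|}{|f(x)-f(z)|}\le\eta\left(\frac{|x-y|}{|x-z|}\right)
$$
for a homeomorphism $\eta$ of $[0,\infty)$ and all triples of distinct points. A \emph{quasisymmetry} between two sets is a quasisymmetric embedding of one onto the other.

Bonk and Merenkov proved that the quasisymmetries of $S_p$ onto itself are isometries, first for $p=3$ \cite{BM1} and then for all odd $p$ \cite[Theorem~1.1]{BM2}. Another family of carpets was treated in \cite{ZS}. Recently Wang and Wen \cite{WW} showed that a quasisymmetry of any grid carpet onto another is a symmetry of $Q$. All these theorems concern surjective maps. Our main result removes this hypothesis for the standard carpets.

\begin{theorem}\label{thm:standard}
Let $p\ge3$ be odd. Then every quasisymmetric embedding of $S_p$ into $S_p$ is a similarity of $S_p$ onto one of its cells.
\end{theorem}

A homeomorphism between carpets preserves the peripheral circles, that is, the boundaries of the complementary regions. The methods of the papers just cited depend on this. An embedding, on the other hand, could a priori send every peripheral circle to a curve with parts of the target on both sides, and its image could be nowhere dense.

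Theorem~\ref{thm:standard} follows from a local statement. To a symmetric grid carpet $K$ we associate in Section~\ref{sec:energy} its \emph{critical exponent} $q(K)\in(1,2)$. This is the exponent for which the discrete capacities between opposite sides of $K$ stay away from $0$ and $\infty$. It is known to equal the Ahlfors regular conformal dimension of $K$ (see \cite{CP,BK}), but our proofs do not use this description.

\begin{theorem}\label{thm:main}
Let $K$ and $K'$ be symmetric grid carpets with $q(K)\ge q(K')$, and let $U\sub K$ be connected and relatively open. Then every quasisymmetric embedding $f\colon U\to K'$ is the restriction of a similarity.
\end{theorem}

The inequality is automatic if $K=K'$. For different standard carpets, which are quasisymmetrically inequivalent by \cite{BM1}, we obtain the following stronger conclusion.

\begin{corollary}\label{cor:different}
If $p\ne p'$ and $S_p$ embeds quasisymmetrically into $S_{p'}$, then $q(S_p)<q(S_{p'})$. In particular, two different standard carpets cannot each embed quasisymmetrically into the other.
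\end{corollary}

If the image is known to be open, then neither symmetry nor a condition on dimensions is needed.

\begin{theorem}\label{thm:open}
Let $K$ and $K'$ be arbitrary grid carpets. Then every quasisymmetry of a connected relatively open subset of $K$ onto a relatively open subset of $K'$ is the restriction of a real affine map.
\end{theorem}

An affine map of $K$ onto $K'$ preserves the convex hull $Q$. So Theorem~\ref{thm:open} contains the rigidity theorem of Wang and Wen.

The map $L(x,y)=(2x,y)$ shows what cannot be improved in these statements. If $K$ has base $5$ and discards $(\frac15,\frac45)^2$, then $L/5$ embeds $K$ into $S_5$. So the inequality in Theorem~\ref{thm:main} cannot be omitted. Next, take base $6$, let $K$ discard $\big((\frac16,\frac13)\cup(\frac23,\frac56)\big)\times(\frac13,\frac23)$, and let $K'$ discard $(\frac13,\frac23)^2$. Then $L/6$ maps $K\setminus\partial Q$ onto a relatively open subset of $K'$. So the maps in Theorem~\ref{thm:open} need not be similarities. Both assertions follow directly from formula \eqref{eq:P} below. We do not know whether every quasisymmetric self-embedding of a grid carpet without symmetry is affine.

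For other types of carpets, Merenkov constructed an example all of whose quasisymmetric self-embeddings are onto \cite{Me3}, and proved local rigidity results for carpet boundaries of hyperbolic groups \cite{Me4}.

The proof of Theorem~\ref{thm:open} rests on Bonk's uniformization theorem \cite{Bo} and Merenkov's theory of Schottky maps \cite{Me1,Me2}. We apply these to rescalings of the given map, as was done in \cite{BLM,BM2}. Like Wang and Wen \cite{WW}, we then exploit translations along rows of cells.

Theorem~\ref{thm:main} requires different tools. The first is that, at the critical exponent, the energy measure of the potential between two opposite sides of the carpet is a doubling measure (Theorem~\ref{thm:doubling}). It follows that the locations and scales at which an embedding misses a definite part of the target carry little energy. At all other locations and scales the embedding is nearly a similarity. This leads to distortion estimates that \emph{do not depend on the embedding}. They therefore hold for all iterates of a self-embedding at once, and a recurrence argument shows that suitably normalized self-embeddings of weak tangents are onto.

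Section~\ref{sec:tiles} fixes notation, and Section~\ref{sec:open} contains the proof of Theorem~\ref{thm:open}. Sections~\ref{sec:energy} and~\ref{sec:doubling} deal with potential theory on a single carpet. The uniform estimates are derived in Sections~\ref{sec:uniform} and~\ref{sec:tangent}, and the remaining results are proved in Section~\ref{sec:proofs}.

\section{Tiles and exact maps}\label{sec:tiles}

From now on $K$ and $K'$ are grid carpets with bases $p$ and $p'$, and primed objects belong to $K'$. Unless otherwise indicated, constants $C$ and those implicit in $\asymp$ depend only on the carpets. Balls $B(x,r)$ are open Euclidean disks.

Put $P=K+\Z^2$. If $H_*$ is the union of the regions discarded in the first step, then
\begin{equation}\label{eq:P}
P=\{z\in\C: p^nz\notin H_*+\Z^2\text{ for all }n\ge0\}.
\end{equation}
In particular, $pP\sub P$. For $n\ge0$, an $n$-\emph{tile}, or tile of \emph{level} $n$, is a closed square of the grid $p^{-n}\Z^2$ whose interior meets $P$. It is a tile \emph{of} $K$ if it lies in $Q$. For an $n$-tile $T$ let $\psi_T$ be the map of the form $z\mapsto p^{-n}z+t$ that sends $Q$ to $T$. The cell $P\cap T=\psi_T(K)$ contains $\partial T$.

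The components of $\C\setminus P$ are the \emph{holes}. Those of level $n\ge1$ are the components of the sets $\psi_T(H_*)$, where $T$ is an $(n-1)$-tile. Holes are polygonal Jordan regions of finitely many shapes, and distinct holes of levels at most $n$ have distance at least $p^{-n}$ from each other and from $\partial Q$. So the peripheral circles of $K$ are uniformly relatively separated uniform quasicircles. The sets $P$ and $p^{-m}P$ agree outside the holes of level at most $m$.

Two $n$-tiles are \emph{adjacent} if they share a side. A family of $n$-tiles is \emph{linked} if it is connected under adjacency. A \emph{block} is a rectangle that is a union of tiles of $K$ of one level.

\begin{lemma}\label{lem:geom}
{\rm(a)} The $n$-tiles of $K$ that meet a given compact connected subset of $K$ form a linked family.

{\rm(b)} If $x\in K$ and $r\ge p^{-n}$, then the $n$-tiles of $K$ that meet $B(x,r)$ belong to a linked family of $n$-tiles of $K$ contained in $B(x,Cr)$.

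{\rm(c)} If $\Omega$ arises from the interior of a block $X$ by deleting the closures of finitely many holes, then $K\cap\Omega$ is path connected and dense in $K\cap X$.
\end{lemma}

\begin{proof}
For (a) it suffices to consider a single point. The only possible obstruction is a grid vertex at which exactly two diagonally opposite squares are tiles. This is excluded, because holes are Jordan regions with disjoint closures.

Given a polygonal path in $Q$ with endpoints in $K$, replace each of its excursions into a hole by the shorter boundary arc of this hole with the same endpoints. The result is a path in $K$, and the length increases by a bounded factor at most. Applied to segments, this gives (b), in view of (a). Applied to paths in the region $\Omega$, it gives the first part of (c). Density holds because $\Omega$ contains the interiors of all sufficiently small tiles in $X$.
\end{proof}

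A \emph{plane map} is a quasisymmetry of $\C$ onto itself, of either orientation. We use the standard compactness property of these maps: if $F_j$ are $\eta$-quasisymmetric plane maps and the sets $F_j(Q)$ are uniformly bounded with diameters bounded below, then a subsequence converges locally uniformly to a plane map, and the inverses converge as well.

\begin{lemma}\label{lem:extend}
If $X$ is a block and $f\colon K\cap X\to\C$ is a quasisymmetric embedding, then each $x\in K\cap X$ has a neighborhood in $K\cap X$ on which $f$ agrees with a plane map.
\end{lemma}

\begin{proof}
A quasisymmetric embedding into the sphere of a planar carpet whose peripheral circles are uniform quasicircles extends to a quasiconformal homeomorphism of the sphere \cite[Proposition~5.1]{Bo}. Let $F$ be such an extension of $f$. Postcompose it with a diffeomorphism that is the identity near $f(x)$ and sends $F(\infty)$ to $\infty$. This gives a quasiconformal, and hence quasisymmetric, homeomorphism of $\C$.
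\end{proof}

Adapting a term from \cite{WW}, we call a plane map $F$ \emph{exact on} a set $X$ if
$$
F(P\cap X)=P'\cap F(X).
$$
Let $\Lambda'$ be the group of maps $A(z)=(p')^kz+t$ with $k\in\Z$ and $t\in\Z[1/p']^2$. For such a map and all large $m$ we have $(p')^{-m}P'=A((p')^{-m-k}P')$. Hence
\begin{equation}\label{eq:common}
A(P')\sub(p')^{-m}P',
\end{equation}
and these two sets agree outside a locally finite family of complementary components of $A(P')$.

\begin{lemma}\label{lem:rescale}
Let $F$ be a plane map with $F(K)\sub P'$. For the tiles $T$ of $K$ one can choose $A_T\in\Lambda'$ such that
$$
A_T(P'\cap F(T))=P'\cap A_T(F(T)),
$$
and such that each sequence of maps $F_T:=A_T\circ F\circ\psi_T$ has a subsequence that converges to a plane map.
\end{lemma}

\begin{proof}
Consider the open squares formed by four squares of a grid $(p')^{-m}\Z^2$, $m\ge0$, around a vertex. The part of $P'$ in such a square is determined by which of the four squares are tiles. Fix one model for each of the finitely many patterns that occur.

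If $\diam F(T)<1/2$, let $m$ be maximal with $\diam F(T)<(p')^{-m}/2$. Then $F(T)$ lies in an open square as above, and we let $A_T$ map this square to its model. For the finitely many other tiles let $A_T$ be the identity. The maps $F_T$ are uniformly quasisymmetric, and the sets $F_T(Q)$ are uniformly bounded with diameters bounded below.
\end{proof}

\section{Schottky maps and the proof of Theorem~\ref{thm:open}}\label{sec:open}

A \emph{Schottky set} is the complement in the sphere of a family of open round disks with disjoint closures. A \emph{Schottky map} is a local homeomorphism from a relatively open part of a Schottky set $S\sub\C$ into $S$ that has a continuous non-vanishing complex derivative along $S$. We need three results of Merenkov \cite{Me1,Me2}, in the form given in \cite[Theorems~4.1--4.3]{BM2}. Suppose that $S$ is locally porous and has measure zero, and that $U$ is an open set with $U\cap S$ connected.

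\begin{enumerate}
\item[(S1)] An orientation-preserving quasiconformal embedding $g$ of $U$ with $g(U\cap S)=g(U)\cap S$ restricts to a Schottky map on $U\cap S$.
\item[(S2)] Two Schottky maps on $U\cap S$ are equal if they agree on a set with a limit point in $U\cap S$.
\item[(S3)] Suppose that some Schottky map on $U\cap S$ other than the identity has a fixed point. Let $g_j$ be Schottky maps that are homeomorphisms of $U\cap S$ onto relatively open subsets of $S$. If they converge locally uniformly to a homeomorphism $g$ onto a relatively open subset of $S$, then $g_j=g$ for large $j$.
\end{enumerate}

Let $V\sub\inte(Q)$ be open with $K\cap V$ connected. A \emph{local symmetry on} $V$ is an orientation-preserving plane map $G$ with $G(V)\sub\inte(Q)$ and $G(K\cap V)=K\cap G(V)$.

\begin{lemma}\label{lem:schottky}
{\rm(a)} A local symmetry on $V$ that is the identity on a non-empty relatively open subset of $K\cap V$ is the identity on $K\cap V$.

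{\rm(b)} If $V$ is the interior of a tile, and local symmetries $G_j$ on $V$ converge uniformly on $V$ to the identity, then $G_j$ is the identity on $K\cap V$ for large $j$.
\end{lemma}

\begin{proof}
By \cite[Corollary~1.2 and Proposition~5.1]{Bo}, a carpet whose peripheral circles are uniformly relatively separated uniform quasicircles is mapped onto a Schottky set $S\sub\C$ by a quasiconformal homeomorphism of the sphere. This applies to $K$. Since $K$ has holes at all locations and scales, $S$ is locally porous and has measure zero. After conjugation, (a) follows from (S1) and (S2), and (b) from (S1) and (S3). The auxiliary map in (S3) is the homothety of the tile onto a smaller tile contained in its interior.
\end{proof}

\begin{lemma}\label{lem:identity}
Let $F_1,F_2$ be plane maps that are exact on a block $X$, and let $A\in\Lambda'$. If $F_1=A\circ F_2$ on a cell in $X$, then this holds on $K\cap X$.
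\end{lemma}

By rescaling, the lemma also applies to a finite row of unit squares.

\begin{proof}
Put $F_3=A\circ F_2$. For large $m$, each of $P'$ and $A(P')$ agrees with $(p')^{-m}P'$ outside a locally finite family of its complementary components. A hole of $P'$ that meets $F_1(\inte(X))$ avoids $F_1(\partial X)$, and so by exactness it is the image of a hole in $X$. The same applies to $A(P')$ and $F_3$. Hence there is a set $\Omega$ as in Lemma~\ref{lem:geom}(c) such that
$$
z\in K\iff F_i(z)\in(p')^{-m}P'\qquad(z\in\Omega,\ i=1,3).
$$
The map $G=F_3^{-1}\circ F_1$ fixes the boundary of a square pointwise and so preserves orientation. Let $Z\ne\emptyset$ be the relative interior of its fixed point set in $K\cap\Omega$. If $x\in\overline Z\cap\Omega$, then $G(x)=x$, and $G$ is a local symmetry on a suitable neighborhood of $x$. So $x\in Z$ by Lemma~\ref{lem:schottky}(a). The claim follows, because $K\cap\Omega$ is connected and dense in $K\cap X$.
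\end{proof}

\begin{proposition}\label{prop:affine}
If a plane map $F$ is exact on a block $X$, then it agrees on $K\cap X$ with an affine map.
\end{proposition}

\begin{proof}
\emph{Step 1: finitely many rescalings.} Suppose first that $F$ is exact on $Q$. Write $[h]$ for the class of $h|K$ modulo postcomposition with elements of $\Lambda'$. We claim that
$$
\cS(F)=\{[F\circ\psi_T]:T\text{ is a tile of }K\}
$$
is finite. Otherwise Lemma~\ref{lem:rescale} gives maps $F_j=F_{T_j}$ in distinct classes that converge to a plane map $F_\infty$. The maps $F_j$ are exact on $Q$. So is $F_\infty$: clearly $F_\infty(K)\sub P'$, and if $z\in\inte(Q)$ and $F_\infty(z)\in P'$, then the points $F_j^{-1}(F_\infty(z))$ tend to $z$ and eventually lie in $K$.

Fix a tile in $\inte(Q)$. For large $j$ the maps $F_\infty^{-1}\circ F_j$ are local symmetries on its interior. Lemmas~\ref{lem:schottky}(b) and~\ref{lem:identity} show that $F_j=F_\infty$ on $K$ for large $j$, a contradiction.

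The map $[h]\mapsto[h(\cdot/p)]$ sends $\cS(F)$ into itself. It is injective by Lemma~\ref{lem:identity}, and so it has finite order. Thus there is a power $b>1$ of $p$ with
\begin{equation}\label{eq:return}
[h(\cdot/b)]=[h]\quad\text{for all }[h]\in\cS(F).
\end{equation}

\emph{Step 2: rows.} Suppose that $F$ is exact on a horizontal row $Y$ of tiles. We show that $F$ is affine on the bottom and on the top side of $Y$, with the same derivative on both.

After rescaling we have $Y=[0,j_0]\times[0,1]$ with $j_0\in\N$. By \eqref{eq:return} there is $A\in\Lambda'$ with $F(z/b)=A(F(z))$ on $K$. On $\Sigma=P\cap([0,\infty)\times[0,1])$ we can therefore define
$$
\widetilde F(z)=A^{-k}(F(z/b^k)),\qquad k\text{ large}.
$$
On each finite row, $\widetilde F$ is an exact map followed by an element of $\Lambda'$. So $\widetilde F=F$ on $P\cap Y$ by Lemma~\ref{lem:identity}. The classes $[\widetilde F(\cdot+j)]$, $j\in\N$, lie in $\cS(F)$, and hence two of them coincide. Using Lemma~\ref{lem:identity} again, we obtain $l\in\N$ and $A_1\in\Lambda'$ with
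$$
\widetilde F(z+l)=A_1(\widetilde F(z))\quad\text{on }\Sigma.
$$

Take $F(0)$ as the origin in the target. Then $A(z)=\alpha z$ and $A_1(z)=\beta z+v$, where $\alpha,\beta>0$ and $v\ne0$. We have $\widetilde F(jl)=(1+\beta+\dots+\beta^{j-1})v$ and $\widetilde F(bjl)=\widetilde F(jl)/\alpha$. Therefore
$$
1+\beta^j+\dots+\beta^{(b-1)j}=1/\alpha\quad\text{for all }j\in\N.
$$
This forces $\beta=1$ and $\alpha=1/b$. Hence $\widetilde F(jl/b^k)=jv/b^k$ for all $j,k\in\N$, and so $\widetilde F(t)=tv/l$ for $t\ge0$.

We have shown that a map that is exact on a row is affine on its bottom side. The mirror image of $K$ is also a grid carpet, and so the same is true for the top side. Thus $\widetilde F$ is affine on $[0,\infty)\times\{1\}$. Its derivative there is $v/l$, because $\widetilde F(z+l)=\widetilde F(z)+v$.

\emph{Step 3: conclusion.} Step~2 applies to columns as well. So on the boundary of each tile in $X$ the map $F$ agrees with an affine map, and adjacent tiles give the same affine map. For large $n$ we obtain a single affine map that agrees with $F$ on the boundaries of all $n$-tiles in $X$. It is determined by $F|\partial X$ and so does not depend on $n$. These boundaries are dense in $K\cap X$.
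\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
Let $f\colon U\to f(U)$ be the given map, and $x\in U$. Let $X$ be an $n$-tile of $K$ containing $x$, or the union of two such tiles that are adjacent. If $n$ is large, then $f$ agrees on $K\cap X$ with a plane map $F$ by Lemma~\ref{lem:extend}. We have $F(X)\sub Q$, since $F(\partial X)\sub Q$.

Let $H\sub X$ be a hole. The set $f(K\cap\inte(X))$ is open in $K'$, contains $\partial F(H)$, and avoids $F(H)$. So $K'\cap F(H)$ is open and closed in $K'$, and hence empty. Thus $F$ is exact on $X$. By Proposition~\ref{prop:affine} and Lemma~\ref{lem:geom}(a), $f$ is affine near $x$. Since $U$ is connected and an affine map is determined by its values on a cell, $f$ is affine.
\end{proof}

We will need two properties of the affine maps that occur here.

\begin{lemma}\label{lem:affine}
Let $L$ be an invertible affine map that is exact on a tile $T$.

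{\rm(a)} There is $m\in\N$ such that $L^{-1}(P')\sub p^{-m}P$.

{\rm(b)} If $K$ and $K'$ are symmetric, then $L$ is a similarity.
\end{lemma}

\begin{proof}
(a) The set $L(T)$ contains a tile for $K'$, and $L^{-1}$ is exact on it, with the carpets interchanged. So it is enough to prove $L(P)\sub(p')^{-m}P'$ for some $m$. Since $\psi_T^{-1}(P)\sub P$, we may assume that $T=Q$.

The elements of $\cS(L)$ are now cosets $\Lambda'h$ of affine maps. For $e\in\{1,i\}$, relation \eqref{eq:return} gives $[h(\cdot+e)]=[h((\cdot+e)/b)]\in\cS(L)$. So precomposition with these two translations permutes the finite set $\cS(L)$, and we get an action of $\Z^2$ on it. It follows that each set $L(K+j)$, $j\in\Z^2$, lies in $A(P')$ for some $A\in\Lambda'$. It also follows that for some $l\in\N$ the two constant vectors $L(z+le)-L(z)$ lie in $\Z[1/p']^2$. For large $m$ the set $(p')^{-m}P'$ is invariant under translation by these vectors, and by \eqref{eq:common} it contains $L(K+j)$ for $j\in\{0,\dots,l-1\}^2$. So it contains $L(P)$.

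(b) The map $L$ sends the holes in $T$ bijectively to the holes of $P'$ in $L(T)$. Their sides are parallel to the axes. So, up to an interchange of the coordinates, the linear part of $L$ is diagonal, say with entries $\alpha,\beta$. For a symmetric carpet the ratios of width to height of the holes form a finite set that is invariant under $t\mapsto1/t$. All ratios for $K$ occur in $T$, and all ratios for $K'$ occur in $L(T)$. So multiplication by $|\alpha/\beta|$ maps one such set onto another, which implies $|\alpha|=|\beta|$.
\end{proof}

\section{Discrete energies}\label{sec:energy}

For the rest of the paper all grid carpets are symmetric. The estimates in this section are of a known type. The folding argument and the multiplicative inequalities follow Bourdon and Kleiner \cite{BK}; see \cite{Mu} for general versions and their history. We include proofs, because we need the statements in a particular form.

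Let $\Gamma_n\sub K$ be the plane graph formed by the corners and sides of the $n$-tiles of $K$. Fix $q>1$ for the moment, put $q^*=q/(q-1)$, and allow constants to depend on $q$. A \emph{weight} $\rho$ is a non-negative function on the edges. We write $\|\rho\|$ for its $\ell^q$-norm, and $\rho(E)$ for its sum over the edges of a subgraph $E$. A function $w$ on the vertices gives the weight $|dw|(\{x,y\})=|w(x)-w(y)|$.

Let $M_n=M_n(q)$ be the minimum of $\|dw\|^q$ over all $w$ with $w=0$ on the left and $w=1$ on the right side of $Q$. The minimizer $u_n$ is unique and takes values in $[0,1]$. By uniqueness,
\begin{equation}\label{eq:sym}
u_n(x,1-y)=u_n(x,y),\qquad u_n(1-x,y)=1-u_n(x,y).
\end{equation}
For each weight $\rho$ there is a path $\gamma$ from the left to the right side with
\begin{equation}\label{eq:cross}
\rho(\gamma)\le M_n^{-1/q}\|\rho\|.
\end{equation}
To see this, use the truncated and normalized $\rho$-distance from the left side as a competitor $w$.

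\begin{lemma}\label{lem:net}
Let $\cX$ be a finite linked family of $k$-tiles with union $X$. Let $n\ge k$, and let $\rho$ be a weight on the graph formed by the $n$-tiles in $X$. Then there is a connected subgraph $\cN$ with
$$
\rho(\cN)\le8\,\#\cX\,M_{n-k}^{-1/q}\|\rho\|
$$
and the following properties. For each $T\in\cX$ the set $\cN\cap T$ is connected and meets all four sides of $T$, and $\cN$ meets every continuum in $X$ of diameter at least $3p^{-k}$.
\end{lemma}

We call a subgraph with the last two properties a \emph{net} for $\cX$.

\begin{proof}
Apply \eqref{eq:cross} on $\Gamma_{n-k}$ to the weight $\sum_{T,g}\rho\circ\psi_T\circ g$, where $T\in\cX$ and $g$ runs through the symmetries of $Q$. Let $E$ be the union of the eight images of the resulting path. Horizontal crossings of $Q$ meet vertical ones, and so $E$ is connected. Put $\cN=\bigcup_{T\in\cX}\psi_T(E)$. The bound for $\rho(\cN)$ is clear.

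By symmetry, $(E+\Z^2)\cap Q=E$. So $\cN\cap T=\psi_T(E)$, and $\cN$ is connected. Each horizontal or vertical strip between consecutive integer lines contains a path in $E+\Z^2$ that joins its two ends. A continuum that avoids $E+\Z^2$ crosses none of these strips and has diameter less than $3$. This gives the last property.
\end{proof}

For upper bounds we use the map $\Theta_{k,n}$ on the vertices of $\Gamma_n$ that is given on each $k$-tile $T$ of $K$ by
$$
\Theta_{k,n}(\psi_T(x,y))=\psi_T\big(u_{n-k}(x,y),u_{n-k}(y,x)\big).
$$
It is well defined by \eqref{eq:sym}, and it maps the vertices in $T$, or in a side of $T$, into that same set. If $\varphi$ is $\kappa$-Lipschitz on $T$, then
\begin{equation}\label{eq:lip}
\sum_{e\sub T}|d(\varphi\circ\Theta_{k,n})|(e)^q\le C(\kappa p^{-k})^qM_{n-k}.
\end{equation}

\begin{lemma}\label{lem:critical}
There is $q\in(1,2)$ such that $M_n(q)\asymp1$ for all $n$.
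\end{lemma}

\begin{proof}
Let $q>1$ and $1\le k\le n$. Extend $u_k$ bilinearly to each $k$-tile and use this function as $\varphi$ in \eqref{eq:lip}. This gives $M_n\le CM_kM_{n-k}$.

For the reverse inequality, choose for each $k$-tile $T$ of $K$ a linked family as in Lemma~\ref{lem:geom}(b), with $x$ a corner of $T$ and $r=10p^{-k}$. These families have bounded size and bounded overlap. Let $\cN_T$ be the net that Lemma~\ref{lem:net} gives for this family and the restriction of $|du_n|$. It has diameter at least $3p^{-k}$. So it contains a continuum of diameter $3p^{-k}$ that meets $T$, and it therefore meets $\cN_{T_1}$ whenever $T_1$ meets $T$.

Define a weight on $\Gamma_k$ by $\sigma(e)=\sum_{T\supseteq e}|du_n|(\cN_T)$. The nets along a left-right path $\gamma$ in $\Gamma_k$ have a connected union that meets both vertical sides of $Q$. Hence $\sigma(\gamma)\ge1$, and \eqref{eq:cross} gives $M_k\le\|\sigma\|^q\le CM_n/M_{n-k}$.

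The two inequalities imply $M_n\asymp\lambda(q)^n$ for some $\lambda(q)>0$. As $\Gamma_n$ has at most $4p^{2n}$ edges, comparison of $\ell^q$-norms shows that $\lambda$ is continuous. The competitor $w(x,y)=x$ gives $\lambda(2)<1$. The graph $\Gamma_n$ contains $2^n$ disjoint horizontal segments of length $1$. So $\lambda(q)\ge2p^{1-q}$, which exceeds $1$ for $q$ near $1$. Thus $\lambda(q)=1$ for some $q\in(1,2)$.
\end{proof}

Until the end of Section~\ref{sec:doubling} we fix such an exponent $q$.

\begin{lemma}\label{lem:cutoff}
Let $x\in\C$ and $0<r\le1$.

{\rm(a)} For $n\ge n_0(r)$ there is a function $\chi$ on the vertices of $\Gamma_n$ such that $\chi=1$ on $B(x,r)$, $\chi=0$ outside $B(x,2r)$, $\|d\chi\|\le C$, and $|d\chi|$ is supported on edges contained in $B(x,2r)\setminus B(x,r)$.

{\rm(b)} For $\eps>0$ there is $\delta=\delta(\eps)\in(0,1)$ such that for $n\ge n_0(r,\eps)$ there is a function $\chi$ with $\chi=1$ on $B(x,\delta r)$, $\chi=0$ outside $B(x,r/2)$, and $\|d\chi\|\le\eps$.
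\end{lemma}

\begin{proof}
For (a), let $k$ be minimal with $p^{-k}\le r/10$. Take $\chi=\varphi\circ\Theta_{k,n}$, where $\varphi$ is $(3/r)$-Lipschitz, equals $1$ on $B(x,4r/3)$, and vanishes outside $B(x,5r/3)$. Then use \eqref{eq:lip}. For (b), average the functions from (a) for the radii $2^{-2}r,\dots,2^{-N-1}r$. Their gradients have disjoint supports, so the average satisfies $\|d\chi\|\le CN^{1/q-1}$.
\end{proof}

We next introduce the function conjugate to $u_n$, as in the classical construction of rectangle tilings from planar networks \cite{BSST}. Send along each edge a current of strength $|du_n|^{q-1}$ in the direction in which $u_n$ increases. By minimality this flow is divergence-free off the vertical sides of $Q$, and summation by parts shows that its total flux is $M_n$.

As \emph{faces} we take the bounded faces of $\Gamma_n$, together with one face below $Q$ and one above $Q$. By planarity there is a function $v_n$ on the faces, equal to $0$ below $Q$ and to $M_n$ above $Q$, whose value on the left of an edge exceeds its value on the right by the current along this edge. Let $J_e$ be the interval between the two values at $e$. It has length $|du_n|(e)^{q-1}$. Edges in the vertical sides of $Q$ carry no current, and for them we put $J_e=\emptyset$.

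The parameter $t\in\R$ will always avoid the finitely many values of $v_n$. Let $\gamma_t$ be the union of the edges with $t\in J_e$, directed by the current. Around a vertex off the vertical sides, incoming and outgoing edges of $\gamma_t$ alternate. There are no directed cycles, since $u_n$ increases strictly along these edges. Exactly one edge of $\gamma_t$ leaves the left side if $0<t<M_n$, and none does otherwise. So for $0<t<M_n$ the set $\gamma_t$ is a single path from the left to the right side along which $u_n$ increases, and for other $t$ it is empty. For every weight $\sigma$ we have
\begin{equation}\label{eq:fubini}
\int\sigma(\gamma_t)\,dt=\sum_e\sigma(e)\,|du_n|(e)^{q-1}.
\end{equation}

Given an edge $e$, take $\chi$ as in Lemma~\ref{lem:cutoff}(b) with $r=1$ and $x\in e$. For large $n$ we have $|d\chi|(\gamma_t)\ge1$ if $t\in J_e$. So $|J_e|\le\eps M_n^{1/q^*}$ by \eqref{eq:fubini} and H\"older's inequality. Consequently,
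\begin{equation}\label{eq:small}
\omega_n:=\max_e|du_n|(e)\to0\quad\text{as }n\to\infty.
\end{equation}
In particular, $M_n(s)\le\omega_n^{s-q}M_n(q)\to0$ for $s>q$. This shows that only one exponent $q>1$ satisfies $M_n(q)\asymp1$. It is the \emph{critical exponent} $q(K)$.

Finally, we define $v_n$ at each vertex as its value on one of the incident faces. Then the following is true.

\begin{enumerate}
\item[(V1)] At the vertices of $\gamma_t$ we have $|v_n-t|\le4\omega_n^{q-1}$.
\item[(V2)] A path on whose vertices $v_n-t$ takes both signs meets $\gamma_t$.
\end{enumerate}

For (V2), note that $v_n-t$ has constant sign on the faces around a vertex outside $\gamma_t$, and that neighboring vertices share a face.

\section{The energy measure}\label{sec:doubling}

Let $\mu_n$ be the measure that places the mass $|du_n|(e)^q$ at the midpoint of each edge $e$. Its total mass is $M_n\asymp1$. We pass to a subsequence along which $\mu_n$ converges weakly to a non-zero measure $\mu$ on $K$.

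\begin{theorem}\label{thm:doubling}
A further subsequence of $\{u_n\}$ converges at all vertices to a continuous function $u\colon K\to[0,1]$. For $x\in K$ and $r>0$ we have
$$
0<\mu(B(x,2r))\le C\mu(B(x,r)),\qquad
\big(\diam u(K\cap B(x,r))\big)^q\le C\mu(B(x,r)).
$$
\end{theorem}

The theorem rests on the next lemma, in which the energy in a ball controls the oscillation on a \emph{larger} ball. We treat $(u_n,v_n)$ like a quasiconformal map. The model is the proof by Heinonen and Koskela \cite{HK} that quasiconformal maps on Loewner spaces are quasisymmetric. Here the conjugate function is controlled only at the dual exponent, and we compensate for this by using pieces of the paths $\gamma_t$ as barriers.

\begin{lemma}\label{lem:osc}
Let $x\in K$, $0<r\le1/16$, and $a>\mu(\overline B(x,r))^{1/q}$. For all large $n$ in our subsequence, the oscillation of $u_n$ on the vertices in $B(x,8r)$ is at most $Ca$.
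\end{lemma}

\begin{proof}
We write $u,v$ for $u_n,v_n$ in this proof. How large $n$ has to be may depend on $x,r,a$, but the constants do not. For large $n$ we have $\mu_n(\overline B(x,r))<a^q$.

\emph{Step 1: a path on which $u$ and $v$ vary little.} Choose a tile $T$ of $K$ with $x\in T$ and side length in $(r/(8p),r/8]$, and denote its level by $k-1$. Then $T\sub B(x,r/4)$. By \eqref{eq:cross} there is a path $E_0$ across $T$ with $|du|(E_0)\le Ca$. Its diameter is at least $3p^{-k}$.

If $t$ lies between two values of $v$ on $E_0$, then $\gamma_t$ meets $E_0$ by (V2), and it leaves $B(x,r/2)$. Apply \eqref{eq:fubini} and H\"older's inequality to $|d\chi|$, where $\chi$ is the function from Lemma~\ref{lem:cutoff}(a) for $B(x,r/4)$. We find that the oscillation of $v$ on $E_0$ is at most $Ca^{q-1}$.

Let $u_*,v_*$ be the values of $u,v$ at a vertex of $E_0$, and put
$$
D=\max\big\{|u-u_*|,\ |v-v_*|^{1/(q-1)}\big\}.
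$$
Then $D\le a_0:=Ca$ on $E_0$. For $j\ge0$ let $a_j=4^ja_0$, and let $\cA_j$ be the set of edges both of whose endpoints satisfy $a_j<D\le4a_j$. These sets are pairwise disjoint. By (V1) and \eqref{eq:small}, for large $n$ the path $\gamma_t$ can contain an edge of $\cA_j$ only if $|t-v_*|\le2(4a_j)^{q-1}$. Since $u$ is monotone on $\gamma_t$, these edges contribute at most $8a_j$ to $|du|(\gamma_t)$. So \eqref{eq:fubini} gives
\begin{equation}\label{eq:area}
\sum_{e\in\cA_j}|du|(e)^q\le Ca_j^q.
\end{equation}

\emph{Step 2: barriers.} By Lemma~\ref{lem:geom}(b) there is a linked family $\cX$ of at most $C$ tiles of $K$ of level $k$ whose union $X$ contains $K\cap B(x,9r)$. Let $N$ be a large integer that will be chosen in terms of $K$ only, and let $\delta=\delta(N^{-2})$ be as in Lemma~\ref{lem:cutoff}(b).

Call a path \emph{large} if it meets $X$ and has diameter at least $\delta p^{-k}$. Cover $X$ by $C(\delta)$ balls of radius $\delta p^{-k}/5$, and add up the weights $|d\chi|$ that Lemma~\ref{lem:cutoff}(a) gives for these balls. We obtain a weight $\sigma$ with $\|\sigma\|\le C(\delta)$ and $\sigma(\beta)\ge1$ for each large path $\beta$.

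Let $I_j^+$ and $I_j^-$ be the intervals defined by
$$
(2a_j)^{q-1}\le\pm(t-v_*)\le(3a_j)^{q-1}.
$$
For $t\in I_j^\pm$ let $\beta_{j,t}$ be the subpath of $\gamma_t$ formed by the vertices with $|u-u_*|\le4a_j$. It may be empty or a single vertex. By (V1), its edges lie in $\cA_j$ if $n$ is large.

Suppose that $\beta_{j,t}$ is large for all $t$ in one of the two intervals. Then \eqref{eq:fubini} and \eqref{eq:area} imply
$$
(3^{q-1}-2^{q-1})a_j^{q-1}\le\sum_{e\in\cA_j}\sigma(e)|du|(e)^{q-1}
\le Ca_j^{q-1}\Big(\sum_{e\in\cA_j}\sigma(e)^q\Big)^{1/q}.
$$
The sets $\cA_j$ are disjoint, so this happens for at most $C(\delta)$ indices $j$. Hence there are a number $j_0$, depending only on $N$ and $K$, and a set $\mathcal J$ of $N$ indices less than $j_0$ with the following property. For $j\in\mathcal J$ we can choose $t_j^\pm\in I_j^\pm$ so that neither of the two \emph{barriers} $\beta_{j,t_j^\pm}$ is large.

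For each barrier $\beta$ that meets $X$, Lemma~\ref{lem:cutoff}(b) gives a function $\chi_\beta$ with $\|d\chi_\beta\|\le N^{-2}$ that equals $1$ on $\beta$ and vanishes outside a ball of radius $p^{-k}/2$. Define
$$
\rho=\frac1N\sum_{j\in\mathcal J}\frac{|du|}{a_j}\mathbf 1_{\cA_j}+\sum_\beta|d\chi_\beta|.
$$
By \eqref{eq:area} we have $\|\rho\|\le CN^{1/q-1}+2/N$. We fix $N$ so large that Lemma~\ref{lem:net} yields a net $\cN$ for $\cX$ with $\rho(\cN)<1$. This net is connected and has diameter at least $p^{-k}$. It therefore avoids all barriers. It meets $E_0$.

\emph{Step 3: conclusion.} We claim that $|u(y)-u_*|\le a_{j_0}$ for all vertices $y\in B(x,8r)$. This will prove the lemma. Suppose that $u(y)>u_*+a_{j_0}$; the other case is symmetric.

Let $E_1$ be the component containing $y$ of the subgraph induced on $\{u\ge u(y)\}$. It reaches the right side of $Q$. Otherwise we could decrease the energy by lowering $u$ on $E_1$ to its largest value at a neighboring vertex outside $E_1$. So $E_1$ contains the right side. It thus contains a continuum of diameter at least $3p^{-k}$ in $B(x,9r)$, and it meets $\cN$.

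Take a simple path in $\cN$ from $E_0$ to $E_1$. For $j\in\mathcal J$ follow it up to the first vertex where $|u-u_*|>3a_j$. If $n$ is large, then $|u-u_*|\le4a_j$ on this initial part. As it avoids the barriers, it avoids both paths $\gamma_{t_j^\pm}$. The inequalities $t_j^-<v<t_j^+$ hold on $E_0$, and by (V2) they persist along the initial part. Its final stretch on which $|u-u_*|>a_j$ therefore consists of edges in $\cA_j$. This stretch has $|du|$-length at least $2a_j-\omega_n\ge a_j$. Summing over $j\in\mathcal J$ we get $\rho(\cN)\ge1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:doubling}]
Let $x,r,a$ be as in Lemma~\ref{lem:osc}, and let $n$ be large. Let $I$ be the set of $t$ for which $\gamma_t$ has a vertex in $B(x,4r)$, and put $\theta(e)=|J_e\cap I|$. Then $\theta\le|du_n|^{q-1}$, with equality on the edges in $B(x,4r)$. The following sums extend over the edges contained in $B(x,8r)$. By the lemma and the monotonicity of $u_n$ on $\gamma_t$,
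$$
\mu_n(B(x,3r))\le\sum\theta^{q^*}\le\sum\theta\,|du_n|\le Ca|I|.
$$
Each $\gamma_t$ with $t\in I$ leaves $B(x,8r)$. With $\chi$ from Lemma~\ref{lem:cutoff}(a) for $B(x,4r)$ we obtain
$$
|I|\le\sum|d\chi|\,\theta\le C(a|I|)^{1/q^*}.
$$
Thus $|I|\le Ca^{q-1}$ and $\mu_n(B(x,3r))\le Ca^q$. Let $n\to\infty$, and then let $a$ decrease to $\mu(\overline B(x,r))^{1/q}$. This gives
$$
\mu(\overline B(x,2r))\le C\mu(\overline B(x,r))\qquad(x\in K,\ 0<r\le1/16).
$$

Since $K$ is compact and connected and $\mu\ne0$, it follows that $\mu$ has full support and is doubling at all scales. A doubling measure on a non-degenerate continuum has no atoms, so $\sup_x\mu(B(x,r))\to0$ as $r\to0$. The vertex sets of the graphs $\Gamma_n$ increase, and a subsequence of $\{u_n\}$ converges on their union. By Lemma~\ref{lem:osc} the limit is uniformly continuous, and its extension to $K$ satisfies the asserted estimate.
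\end{proof}

\section{An energy bound for all embeddings}\label{sec:uniform}

In this section $q=q(K')$, and $u,\mu$ are given by Theorem~\ref{thm:doubling} for the target carpet $K'$. By \eqref{eq:sym} the formula
$$
\Theta((x,y)+j)=(u(x,y),u(y,x))+j,\qquad(x,y)\in K',\ j\in\Z^2,
$$
defines a continuous map $\Theta\colon P'\to\C$ with $|\Theta(z)-z|\le\sqrt2$.

Let $\nu_0$ be the sum of $\mu$ and its reflection in the diagonal. This measure is doubling on $K'$ and invariant under all symmetries of $Q$. Let $\nu$ be the sum of its integer translates. Folding the plane onto $Q$ shows that $\nu_0(B)\le\nu(B)\le9\nu_0(B)$ for balls $B$ of radius at most $1$ centered on $K'$. So for $y\in P'$ and $r\le1/2$ we have
\begin{equation}\label{eq:nu}
\begin{gathered}
\nu(B(y,2r))\le C\nu(B(y,r)),\\
\big(\diam\Theta(P'\cap B(y,r))\big)^q\le C\nu(B(y,r)).
\end{gathered}
\end{equation}
For the second inequality one compares points in different unit squares through a nearby point common to both squares.

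If $X$ is a finite union of tiles for $K$ and $w$ is continuous on $P\cap X$, we set
$$
\cE(w,X)=\limsup_{n\to\infty}\sum_{n\text{-tiles }T\sub X}\big(\diam w(P\cap T)\big)^q.
$$

\begin{lemma}\label{lem:contnet}
Suppose that $q\le q(K)$. Let $\cX$ be a finite linked family of $k$-tiles with union $X$, let $w\colon P\cap X\to\C$ be continuous, and let $s>\cE(w,X)^{1/q}$. Then there is a net $\cN$ for $\cX$ with $\diam w(\cN)\le Cs\,\#\cX$. In particular, if $\cE(w,Q)=0$, then $w$ is constant on $K$.
\end{lemma}

\begin{proof}
For large $n$ the $\ell^q$-norm of $|dw|$ on the graph of level $n$ is at most $4s$. The same is then true for its $\ell^{q(K)}$-norm. Apply Lemma~\ref{lem:net} with the exponent $q(K)$, and use the uniform continuity of $w$ to pass from the vertices to all of $\cN$. If $\cE(w,Q)=0$, take for $\cX$ all $k$-tiles of $K$, and let first $s\to0$ and then $k\to\infty$.
\end{proof}

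Let $F$ be a plane map with $F(K)\sub P'$. For a tile $T$ of $K$ put $d_T=\diam F(T)$. We call $T$ $\eps$-\emph{loose} if there is a point $y_T\in P'\cap F(T)$ with
$$
\dist(y_T,F(K))\ge\eps d_T.
$$
For points in $F(T)$ the distances to $F(K)$ and to $F(K\cap T)$ agree, because $\partial T\sub K$.

\begin{lemma}\label{lem:loose}
{\rm(a)} For each $\eps>0$, the sum of $\big(\diam\Theta(F(K\cap T))\big)^q$ over the $\eps$-loose tiles $T$ of all levels is finite.

{\rm(b)} If $T_j$ is not $(1/j)$-loose for $j\in\N$, then a subsequence of the maps $F_{T_j}$ from Lemma~\ref{lem:rescale} converges uniformly on $K$ to a similarity that is exact on $Q$.
\end{lemma}

\begin{proof}
(a) The ball $B_T=B(y_T,\eps d_T/2)$ avoids $F(\partial T)$ and so lies in $F(\inte(T))$. For $z\in B_T$ we have $\eps d_T/2\le\dist(z,F(K))\le d_T$. Thus, for a given point $z$, the loose tiles with $z\in B_T$ are nested, and their numbers $d_T$ differ by a factor of at most $2/\eps$. By quasisymmetry $d_T$ decays geometrically along nested tiles. So the balls $B_T$ have bounded overlap, with a bound that depends on $F$ and $\eps$. Hence $\sum\nu(B_T)<\infty$. By \eqref{eq:nu}, all but finitely many terms of the sum in question are at most $C(\eps)\nu(B_T)$.

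(b) We may assume that $F_{T_j}$ converges to a plane map $F_\infty$. Then $F_\infty(K)\sub P'$. Let $y\in P'\cap F_\infty(\inte(Q))$. For large $j$ we have $y\in F_{T_j}(Q)$, and so $A_{T_j}^{-1}(y)\in P'\cap F(T_j)$. Our assumption gives
$$
\dist(y,F_{T_j}(K))\le\diam(F_{T_j}(Q))/j\to0.
$$
Hence $y\in F_\infty(K)$, and $F_\infty$ is exact on $Q$. By Proposition~\ref{prop:affine} it agrees on $K$ with an affine map. This map is also exact on $Q$, because the image of $Q$ is determined by that of $\partial Q$. It is a similarity by Lemma~\ref{lem:affine}(b).
\end{proof}

The constant in the next statement does not depend on the distortion function of $F$.

\begin{proposition}\label{prop:energy}
There is a constant $C_0$, depending only on $K$ and $K'$, such that
$$
\cE(\Theta\circ F,T_0)\le C_0\,\nu(F(\inte(T_0)))
$$
for every tile $T_0$ and every plane map $F$ with $F(P\cap T_0)\sub P'$.
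\end{proposition}

\begin{proof}
We may assume that $T_0=Q$. Fix $x_0\in K\cap\inte(Q)$, and put $c_0=\frac12\dist(x_0,\partial Q)$. Each similarity $L$ satisfies
$$
\dist(L(x_0),L(\partial Q))=\sqrt2\,c_0\diam L(\partial Q).
$$
So by Lemma~\ref{lem:loose}(b) there is $\eps>0$, depending on $F$, such that
$$
B\big(F(\psi_T(x_0)),c_0d_T\big)\sub F(\inte(T))
$$
whenever $T$ is not $\eps$-loose. For such tiles of high level, \eqref{eq:nu} gives
$$
\big(\diam\Theta(F(K\cap T))\big)^q\le C_0\,\nu(F(\inte(T))),
$$
where $C_0$ depends only on $c_0$ and $K'$. Sum this over the $n$-tiles that are not $\eps$-loose. The contribution of the other $n$-tiles tends to $0$ as $n\to\infty$ by Lemma~\ref{lem:loose}(a).
\end{proof}

\section{Self-embeddings of weak tangents}\label{sec:tangent}

In this section we apply the preceding results with $K'=K$. By a \emph{weak tangent} we mean a union $W\supseteq K$ of integer translates of $K$ with the following property. For every $R>0$ there are tiles $T$ of $K$ of arbitrarily high level such that
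\begin{equation}\label{eq:tangent}
W\cap B(0,R)=\psi_T^{-1}(K)\cap B(0,R).
\end{equation}
A tile \emph{of} $W$ is a tile whose cell lies in $W$. By Lemma~\ref{lem:geom}(b), any finitely many $k$-tiles of $W$ belong to a finite linked family of $k$-tiles of $W$.

\begin{lemma}\label{lem:distortion}
Let $T_1,T_2$ be tiles of a weak tangent $W$, and let $E_i\sub\inte(T_i)$ be compact sets. Then there is a constant $C_1$ such that
$$
|G(z)-G(x)|\le C_1|G(y)-G(x)|\qquad(x\in E_1,\ y\notin T_1,\ z\in E_2)
$$
holds for all plane maps $G$ with $G(W)\sub W$.
\end{lemma}

\begin{proof}
Choose $k$ with $p^{-k}<\dist(E_i,\partial T_i)$ for $i=1,2$. Let $\cX$ be a finite linked family of $k$-tiles of $W$ that contains those in $T_1\cup T_2$, and let $X$ be its union. Every net for $\cX$ contains a loop that runs once through the ring of $k$-tiles in $T_i$ along $\partial T_i$. So it separates $E_i$ from $\C\setminus T_i$.

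Let $G,x,y,z$ be given, and put $c=G(x)$. For $l\in\Z$ we construct a function $w_l$ on $P\cap X$. By \eqref{eq:tangent} there are $m\ge l$ and $j\in\Z^2$ with $G(P\cap X)+j\sub p^mK$. Then $F=p^{-l}(G+j)$ maps $P\cap X$ into $P$. Let $\varphi$ be a $1$-Lipschitz function that equals $1$ on $B(F(x),3)$ and vanishes outside $B(F(x),4)$. Put $w_l=\varphi\circ\Theta\circ F$. Then
$$
w_l=1\text{ where }|G-c|\le p^l,\qquad w_l=0\text{ where }|G-c|\ge6p^l.
$$
Subdivide $P\cap X$ into cells whose tiles have images under $F$ of diameter less than $1$, and apply Proposition~\ref{prop:energy} to those on which $w_l\not\equiv0$. As $\nu$ is periodic, this gives
$$
\cE(w_l,X)\le C_0\,\nu(B(F(x),7))\le C.
$$

Now choose $l$ with $p^{l-1}<|G(y)-c|\le p^l$, and let $w$ be the average of the $N$ functions $w_l,w_{l+2},\dots,w_{l+2N-2}$. Since $p^2>6$, at most one of them is non-constant on any sufficiently small cell. So $\cE(w,X)\le CN^{1-q}$. For a suitable $N$ that depends only on $K$ and $\#\cX$, Lemma~\ref{lem:contnet} gives a net $\cN$ with $\diam w(\cN)<1$.

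By the separation property, $G(\cN)$ meets the segment from $c$ to $G(y)$. So $w$ takes the value $1$ on $\cN$. Similarly, $G(\cN)$ meets a ray that starts at $G(z)$ and points away from $c$. If $|G(z)-c|\ge p^{l+2N}$, then $w$ would also take the value $0$ on $\cN$. So the lemma holds with $C_1=p^{2N+1}$.
\end{proof}

Fix three holes $H_1,H_2,H_3$ of level $2$ that lie in corresponding positions in three of the $1$-tiles at the corners of $Q$. Their centroids are not collinear. Fix points $c_i\in H_i$, and a number $\eps_0\in(0,1/4)$ that is smaller than each of the distances $\dist(c_i,\partial H_i)$.

\begin{proposition}\label{prop:tangent}
Let $W$ be a weak tangent and $G$ a plane map with $G(W)\sub W$. If $|G(z)-z|\le\eps_0$ on $K$, then $G$ is the identity on $W$.
\end{proposition}

\begin{proof}
The curve $G(\partial H_i)$ winds around $c_i$. It lies in $W$ and so avoids $H_i$. Hence $H_i\sub G(H_i)$, and $G^{-n}(c_i)\in H_i$ for all $n\ge0$.

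Suppose that $G(W)\ne W$. Since $G(W)$ is closed, there is a tile $T$ of $W$ that avoids $G(W)$. Pick $a\in W\cap\inte(T)$. We apply Lemma~\ref{lem:distortion} to the iterates $G^n$ in two ways.

First let $T_1$ be the $1$-tile containing $H_1$, and take $E_1=\overline{H_1}$, $T_2=T$, $E_2=\{a\}$. With $x=G^{-n}(c_1)$ and $y=G^{-n}(c_2)$ we get
$$
|G^n(a)-c_1|\le C_1|c_2-c_1|.
$$
So the orbit of $a$ is bounded.

Next take $T_1=T$, $E_1=\{a\}$, $T_2=Q$, and $E_2=\overline{H_1}\cup\overline{H_2}$. For $m\ge1$ the point $y=G^m(a)$ lies outside $T$. With $z=G^{-n}(c_i)$ for $i=1,2$, and a new constant $C_1$, we get
$$
|c_1-c_2|\le|c_1-G^n(a)|+|c_2-G^n(a)|\le2C_1|G^{n+m}(a)-G^n(a)|.
$$
So the orbit is infinite and uniformly separated. This contradiction shows that $G(W)=W$.

Let $X$ be a $0$-tile of $W$. Choose $T$ as in \eqref{eq:tangent} for a ball that contains $G(X)$. Then $\psi_T\circ G$ maps $\partial X$, and hence $X$, into $Q$, and it is exact on $X$. By Proposition~\ref{prop:affine} and Lemma~\ref{lem:affine}(b), $G$ agrees with a similarity on $W\cap X$.

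Since $G$ permutes the components of $\C\setminus W$, we have $G(H_i)=H_i$. So the similarity for $X=Q$ fixes the three centroids and is the identity. If $G$ is the identity on the cell of a $0$-tile, then on an adjacent cell it is the identity or the reflection in the common side. Injectivity excludes the reflection. The $0$-tiles of $W$ are linked, and the statement follows.
\end{proof}

By compactness we can transfer this statement back to $K$.

\begin{lemma}\label{lem:propagate}
For each distortion function $\eta$ there is $R\ge1$ with the following property. Let $\Omega$ arise from $\inte(Q)$ by deleting the closures of finitely many holes, and let $G$ be an $\eta$-quasisymmetric plane map with $G(K)\cap\Omega\sub K$. Call an $n$-tile $T$ of $K$ \emph{deep} if its $Rp^{-n}$-neighborhood lies in $\Omega$, and \emph{pinned} if $|G(z)-z|\le\eps_0p^{-n}$ on $K\cap T$. If some deep tile is pinned, then $G$ is the identity on $K$.
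\end{lemma}

\begin{proof}
We claim that for large $R$ the following holds: if an $n$-tile $T$ is deep and pinned, then the $(n+1)$-tiles in $T$ and the $n$-tiles of $K$ adjacent to $T$ are pinned.

Otherwise there are counterexamples $\Omega_j,G_j,T_j$ with $R=j$. The levels of $T_j$ tend to $\infty$, because $\Omega_j\sub Q$. The sets $\psi_{T_j}^{-1}(K)$ are unions of integer translates of $K$. So along a subsequence they eventually agree with a weak tangent $W$ on every bounded set.

The maps $g_j=\psi_{T_j}^{-1}\circ G_j\circ\psi_{T_j}$ are $\eta$-quasisymmetric and move the points of $K$ by at most $\eps_0$. We may assume that they converge to a plane map $g$. For $z\in W$ the points $g_j(z)$ are bounded. For large $j$ they therefore lie in $\psi_{T_j}^{-1}(G_j(K)\cap\Omega_j)\sub\psi_{T_j}^{-1}(K)$, and hence in $W$. Thus $g(W)\sub W$, and $g$ is the identity on $W$ by Proposition~\ref{prop:tangent}. So $g_j$ tends to the identity uniformly on bounded parts of $W$. This contradicts our assumption, and the claim follows.

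Now let $T$ be deep and pinned. Tiles in $T$ are deep, so by induction all of them are pinned. Hence $G$ is the identity on $K\cap T$. Given $z\in K\cap\Omega$, join $K\cap T$ to $z$ by a path in $K\cap\Omega$. For large $n$ the $n$-tiles that meet this path are deep, they form a linked family, and one of them lies in $T$. By the claim they are all pinned. Letting $n\to\infty$ we obtain $G(z)=z$. Such points $z$ are dense in $K$.
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Theorem~\ref{thm:standard}}\label{sec:proofs}

We first treat plane maps.

\begin{proposition}\label{prop:final}
Suppose that $q(K)\ge q(K')$, and let $F$ be a plane map with $F(K)\sub P'$. Then $F$ agrees on $K$ with a similarity that is exact on some tile.
\end{proposition}

\begin{proof}
We may assume that $\diam F(K)>3$. Indeed, we can multiply $F$ by a power of $p'$, and if the new map is exact on a tile of $K$, then so is $F$, because $p'P'\sub P'$.

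Now $\Theta\circ F$ is not constant on $K$, and so $\cE(\Theta\circ F,Q)>0$ by Lemma~\ref{lem:contnet}. This is the only place where the inequality between the exponents is used. By Lemma~\ref{lem:loose}(a), for each $j\in\N$ there is a tile $T_j$ that is not $(1/j)$-loose. By part (b) of that lemma we may assume that $F_{T_j}\to L_0$ uniformly on $K$, where $L_0$ is a similarity that is exact on $Q$.

The maps $G_j=L_0^{-1}\circ F_{T_j}$ are uniformly quasisymmetric and tend to the identity on $K$. They satisfy
$$
G_j(K)\cap Q\sub L_0^{-1}(P')\cap Q=K.
$$
We apply Lemma~\ref{lem:propagate} with $\Omega=\inte(Q)$. A fixed deep tile is pinned for $G_j$ when $j$ is large. Hence $F_T=L_0$ on $K$ for some $T=T_j$. So on $K\cap T$ the map $F$ agrees with the similarity $L=A_T^{-1}\circ L_0\circ\psi_T^{-1}$. We have $L(T)=F(T)$, and $L$ is exact on $T$ by the choice of $A_T$.

By Lemma~\ref{lem:affine}(a) the map $G=L^{-1}\circ F$ sends $K$ into $p^{-m}P$ for some $m$. Let $\Omega$ be obtained from $\inte(Q)$ by deleting the closures of the holes of level at most $m$. Then $G(K)\cap\Omega\sub K$. All tiles in $T$ are pinned for $G$, and some of them are deep, since $K\cap\Omega$ is dense in $K$. A second application of Lemma~\ref{lem:propagate} gives $F=L$ on $K$.
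\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $x\in U$, and consider the $n$-tiles of $K$ that contain $x$. If $n$ is large, then on each of their cells $f$ agrees with a plane map by Lemma~\ref{lem:extend}. After rescaling, Proposition~\ref{prop:final} shows that $f$ is a similarity on each of these cells.

The similarities for two adjacent tiles agree on the common side. So they coincide or differ by the reflection in this side. In the second case the two cells would have the same image, which is impossible. By Lemma~\ref{lem:geom}(a), $f$ agrees with one similarity near $x$. As $U$ is connected, this similarity does not depend on $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:standard} and Corollary~\ref{cor:different}]
Let $f\colon S_p\to S_{p'}$ be a quasisymmetric embedding, and suppose that $q(S_p)\ge q(S_{p'})$. The preceding proof shows that $f$ is the restriction of a similarity $L$ that is exact on some tile $T$. So $L$ maps the holes in $T$ bijectively to the holes in $L(T)$.

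The side lengths of the former are powers of $p$ and include all small powers. The same holds for the latter, with $p'$ in place of $p$. Comparing the ratios of consecutive small side lengths, we find that $p=p'$. This proves the corollary.

It also follows that $L$ scales distances by a power of $p$ and sends axis-parallel squares to axis-parallel squares. Thus $L(z)=p^{-m}(g(z)+t)$, where $m\ge0$, $t\in\C$, and $g$ is a symmetry of $Q$. Then $S_p+t\sub p^mS_p\sub P$, and so $P+t\sub P$. The central hole of $Q$ therefore lies in a complementary component of $P+t$. The only components that are large enough are its translates by elements of $t+\Z^2$. Hence $t\in\Z^2$. So $L(Q)$ is an $m$-tile of $S_p$, and $f$ is a similarity of $S_p$ onto the cell in this tile.
\end{proof}

\end{document}
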